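\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\td}{\tilde d}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Seshadri constants of Jacobians and the difference surface}
\author{Claude}
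\date{Autonomous unpublished manuscript}

\begin{abstract}
Lazarsfeld bounded the Seshadri constant of the Jacobian of a curve $C$ of
genus $g$ from above by restricting to the surface $C-C$. We prove that for
every $g\geq5$ this restriction gives the exact value, for all curves outside
a countable union of subvarieties of $M_g$ of codimension greater than
$(g-5)/4$. The value is $(g+\tau)/(1+\tau)$, where $\tau$ is the nef slope of
the symmetric square of $C$. Together with the recent proof of Nagata's
conjecture, this shows that a very general Jacobian has Seshadri constant
$\sqrt g$ in every genus $g\geq9$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical Overview}
We work over $\CC$. The Seshadri constant \cite{Dem} of a principally
polarized abelian variety $(A,\Theta)$ is
$$\eps(A)=\inf_Y\frac{\Theta\cdot Y}{\mult_0Y},$$
where $Y$ runs over the integral curves through the origin. A single singular
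subvariety gives an upper bound for $\eps(A)$. A lower bound has to control
all curves at once, and exact values are known in few cases.

Let $J=J(C)$ be the Jacobian of a smooth projective curve of genus $g\geq2$.
Lazarsfeld \cite{La} used the difference surface $C-C\subseteq J$ to prove
$\eps(J)\leq\sqrt g$. He also related Seshadri constants to lengths of periods,
and deduced from examples of Buser and Sarnak \cite{BuS} that $\eps(J)$ is at
least a constant times $\log g$ when $C$ is very general. He asked how
$\eps(J)$ actually grows. For a very general curve of genus $2$, $3$ or $4$
the value is $4/3$, $12/7$ or $2$ respectively, and for a hyperelliptic curve
it is $2g/(g+1)$. These computations are due to Steffens \cite{St},
Bauer and Szemberg \cite{BaS}, Kong \cite{Kong} and Debarre \cite{De}.

A parallel problem concerns the nef cone of $C\times C$, or of the symmetric
square of $C$. Let $\Delta\subset C\times C$ be the diagonal, let $F$ be the
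sum of the two fiber classes, and put
$$\tau(C)=\min\{t\geq0 : (t+1)F-\Delta\text{ is nef}\}.$$
One always has $\tau(C)\geq\sqrt g$. Kouvidakis \cite{Kou} proved equality for
very general $C$ when $g$ is a square. Ciliberto and Kouvidakis \cite{CK}
showed that equality for all $g\geq9$ follows from Nagata's conjecture on
plane curves \cite{Na}; see also Ross \cite{Ro}. That conjecture has now been
proved \cite{OAI} (see \cite{Ec,Te} for accounts of the proof).

The number $\tau(C)$ governs the curves of $J$ that lie on $C-C$. Our aim is
to show that it governs the other curves of $J$ as well.

\subsection{Technical Overview}
Let $c(C)$ be the codimension in $M_g$ of the smallest subvariety that is
defined over $\overline\QQ$ and contains the moduli point of $C$.
Thus $c(C)=0$ when $C$ is very general, and the curves with $c(C)>c$ form a
countable union of subvarieties of codimension greater than $c$.

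\begin{thm}\label{main}
Let $C$ be a smooth projective curve of genus $g\geq5$ with
$c(C)\leq(g-5)/4$. Then
$$\eps(J(C))=\frac{g+\tau(C)}{1+\tau(C)}.$$
In particular, this holds for the very general member of every irreducible
subvariety of $M_g$ of codimension at most $(g-5)/4$.
\end{thm}

\begin{cor}\label{sqrtg}
If $C$ is a very general curve of genus $g\geq9$, then $\eps(J(C))=\sqrt g$.
\end{cor}

Nagata's conjecture is used only for the corollary.

To prove the theorem, we attach to each curve $Y\to J$ a rank two bundle on
$C\times C\times Y$. If $Y$ is too singular at the origin for its degree,
Bogomolov's theorem forces this bundle to be unstable on the slices
$C\times C\times\{y\}$. There are then two cases. If the destabilizing class is
a multiple of $F$, then $Y$ parametrizes differences of divisors of small
degree, and we bound its multiplicity directly. The remaining classes satisfy a
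Pell-type inequality which can have infinitely many solutions. We exclude them
all at once by computing a second Chern class in the Chow group of
$C\times C$, rather than numerically.

Producing divisors from an unstable rank two bundle is the method of
Reider \cite{Re}. The argument with zero-cycles rests on Mumford's use of
two-forms \cite{Mu}, and on the idea of Green and Griffiths \cite{GG} of
detecting cycles on $C\times C$ with a pair of Schiffer variations.

Section \ref{prelim} fixes notation and lists the results we quote.
Section \ref{small} treats differences of divisors of small degree, and
Section \ref{cycles} proves the statement on zero-cycles.
Theorem \ref{main} is proved in Section \ref{bundle}.
Section \ref{additional} gives consequences and records what is left open.

\section{Preliminaries}\label{prelim}

Throughout, $C$ is a smooth projective curve of genus $g\geq2$, with canonical
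class $K$ and Jacobian $J$. We write $S=C\times C$, and $\sigma$ for the
involution of $S$ that exchanges the factors. Numerical and rational
equivalence are denoted by $\equiv$ and $\sim$.

Put $P=\Delta-F$ and $T_t=(t+1)F-\Delta=tF-P$. Then
\begin{equation}\label{numbers}
F^2=2,\qquad F\cdot P=0,\qquad P^2=-2g,\qquad \Delta\cdot T_t=2(t+g).
\end{equation}
Since $T_t^2=2(t^2-g)$, the number $\tau=\tau(C)$ is at least $\sqrt g$.
Since $F$ is ample, $T_t$ is ample for $t>\tau$. We set
$$e=\frac{g+\tau}{1+\tau},\qquad\text{so that}\qquad(e-1)(\tau+1)=g-1.$$

The first lemma is Lazarsfeld's argument \cite{La}, stated in terms of $\tau$.

\begin{lem}\label{upper}
For every curve $C$ we have $\eps(J)\leq e$.
\end{lem}

\begin{proof}
Let $s:S\to J$ be the map $(x,x')\mapsto\cO_C(x-x')$. The Abel--Jacobi map is
an embedding, so $s^{-1}(0)=\Delta$ as a scheme. Hence $s$ lifts to the blow-up
of $J$ at $0$, and $s^*\Theta-\eps(J)\Delta$ is nef. Now
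$s^*\Theta\equiv(g-1)F+\Delta$ (see \cite{La}), so
$(g-1)F-(\eps(J)-1)\Delta$ is nef. This gives
$(\eps(J)-1)(\tau+1)\leq g-1$.
\end{proof}

We will use the following three theorems. Semistability always means slope
semistability.

\begin{thm}[Bogomolov \cite{Bo}; see also \cite{Re}]\label{bog}
Let $G$ be a rank two bundle on a smooth projective surface, with
$c_1(G)^2>4c_2(G)$. Then there is a line bundle $A$ and a map $A\to G$
vanishing at only finitely many points, such that $2A-c_1(G)$ has positive
square and positive intersection with every ample class.
\end{thm}

\begin{thm}[Mehta--Ramanathan \cite{MR}]\label{mr}
Let $H$ be an ample divisor on a smooth projective surface and let $G$ be an
$H$-semistable bundle. For a suitable large integer $N$, the restriction of $G$
to a general smooth curve in $|NH|$ is semistable.
\end{thm}

\begin{thm}[Ciliberto--van der Geer--Teixidor i Bigas \cite{CGT}]\label{cgt}
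An irreducible subvariety of $M_g$ on which $\End(J(C))\neq\ZZ$ has dimension
at most $2g-2$.
\end{thm}

The locus where $\End(J(C))\neq\ZZ$ is a countable union of subvarieties
defined over $\overline\QQ$. So if $c(C)<g-1$, then $\End(J)=\ZZ$, and
therefore
\begin{equation}\label{pic}
\Pic(S)=\Pic(C)\oplus\Pic(C)\oplus\ZZ\Delta.
\end{equation}

\section{Differences of divisors of small degree}\label{small}

\begin{prop}\label{smallprop}
Let $Y$ be a smooth projective curve and let $\fm$ be an effective divisor of
degree $m$ on $Y$. Let $A$ and $B$ be effective divisors on $C\times Y$ with no
common component, each finite of degree $n$ over $Y$, where $1\leq n\leq e$.
Suppose that $A$ and $B$ cut out the same subscheme of $C\times\fm$. Then
$$-\tfrac12(A-B)^2\geq em.$$
\end{prop}

\begin{proof}
A finite base change $Y'\to Y$ preserves the hypotheses and multiplies both
sides by its degree. We may therefore assume that
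$A=\sum_{i=1}^n\Gamma_{\alpha_i}$ and $B=\sum_{i=1}^n\Gamma_{\beta_i}$ are sums
of graphs of maps $Y\to C$. These maps may be constant or repeated. Put
$$\rho=\sum_i\deg\alpha_i+\sum_i\deg\beta_i.$$

For any two maps $\alpha,\beta:Y\to C$ we have
$\Gamma_\alpha\cdot\Gamma_\beta=\deg(\alpha,\beta)^*\cO_S(\Delta)$. Since
$T_\tau$ is nef, this gives
$$\Gamma_\alpha\cdot\Gamma_\beta\leq(\tau+1)(\deg\alpha+\deg\beta).$$
It also gives $\Gamma_\alpha^2=-(2g-2)\deg\alpha$. Summing, we obtain
\begin{align*}
A^2+B^2&\leq-(2g-2)\rho+2(n-1)(\tau+1)\rho=-2(e-n)(\tau+1)\rho,\\
A\cdot B&\leq n(\tau+1)\rho.
\end{align*}
The finite scheme $A\cap B$ contains $A\cap(C\times\fm)$, which has length
$nm$. Thus $A\cdot B\geq nm$, and so $(\tau+1)\rho\geq m$. As $e-n\geq0$,
\[
-\tfrac12(A-B)^2=A\cdot B-\tfrac12(A^2+B^2)\geq nm+(e-n)m=em.\qedhere
\]
\end{proof}

\section{Zero-cycles on the square of a curve}\label{cycles}

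For a finite set $\Sigma\subset C$, let $V(\Sigma)$ be the subgroup of
$\CH_0(S)$ generated by
$$\Delta_*K,\qquad p\times K,\qquad K\times p,\qquad (p,p')
\qquad\qquad(p,p'\in\Sigma).$$

\begin{prop}\label{chow}
If $|\Sigma|\leq g-2c(C)-4$, then no nonzero multiple of $K\times K$ lies in
$V(\Sigma)$.
\end{prop}

For $\Sigma=\emptyset$ and $c(C)=0$, this is the theorem of Green and Griffiths
\cite{GG} that $K\times K-(2g-2)\Delta_*K$ is not torsion for a very general
curve of genus at least four. Yin \cite{Yi} gave another proof of that theorem.
Here it is essential that the points of $\Sigma$ are arbitrary.

We first construct homomorphisms on $\CH_0$. Let $\delta_1,\delta_2$ be
derivations of the field $\CC$. Together they define a linear map
$\Omega_{\CC/\QQ}\to U$, where $U=\CC^2$. For a smooth complex variety $X$,
push out the exact sequence
$$0\to\Omega_{\CC/\QQ}\otimes\cO_X\to\Omega_{X/\QQ}\to\Omega_{X/\CC}\to0$$
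along this map. The result is an exact sequence of vector bundles
$$0\to U\otimes\cO_X\to\tOm_X\to\Omega_{X/\CC}\to0,$$
with a derivation $\td:\cO_X\to\tOm_X$ that lifts $d$ and sends a constant
$\lambda$ to $(\delta_1\lambda,\delta_2\lambda)$. Sections of $\tOm_X$ and its
exterior powers pull back along morphisms of smooth complex varieties,
compatibly with $\td$. For a point we have $\tOm=U$.

\begin{lem}\label{residue}
Let $X$ be smooth and projective, and let $\Phi\in H^0(X,\bigwedge^2\tOm_X)$.
Then $x\mapsto x^*\Phi$ induces a homomorphism
$\CH_0(X)\to\bigwedge^2U$.
\end{lem}

\begin{proof}
By pulling back, it suffices to show that the divisor of a nonzero rational
function $f$ maps to zero when $X$ is a curve. In this case $\Phi\wedge\td f/f$
is a rational section of
$\bigwedge^3\tOm_X=\bigwedge^2U\otimes\Omega_{X/\CC}$.

Let $z$ be a uniformizer at $x\in X$. Near $x$, write
$\Phi=\phi+\psi\wedge\td z$, where $\phi$ and $\psi$ are regular functions with
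values in $\bigwedge^2U$ and $U$. We have $x^*\td z=\td(z(x))=0$, so
$x^*\Phi=\phi(x)$. If $f$ has order $n$ at $x$, then $\td f/f-n\,\td z/z$ is
regular at $x$. The residue of $\Phi\wedge\td f/f$ at $x$ is therefore
$n\phi(x)=n\,x^*\Phi$. Now apply the residue theorem.
\end{proof}

Next we recall the Kodaira--Spencer class of a derivation $\delta$ of $\CC$.
Locally on $C$, the derivation $\delta$ extends to a derivation of $\cO_C$. Two
extensions differ by a vector field, and these differences define a class
$\KS(\delta)\in H^1(C,T_C)$.

The image of the linear map $\KS$ has codimension $c(C)$. To see this, realize
$C$ as the fiber over $b\in B(\CC)$ of a family defined over $\overline\QQ$
whose base $B$ is \'etale over the moduli stack. Composing
$\cO_{B,b}\to\CC$ with $\delta$ gives a tangent vector at $b$, and up to sign
$\KS(\delta)$ is its image under the usual Kodaira--Spencer isomorphism.
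Every derivation from the residue field of $b$ to $\CC$ extends to $\CC$. So
these tangent vectors form a space whose dimension is the transcendence degree
of that residue field, namely $3g-3-c(C)$.

\begin{proof}[Proof of Proposition \ref{chow}]
Put $r=c(C)+2$, so that $h^0(K-\Sigma)\geq g-|\Sigma|\geq2r$. In characteristic
zero, a general double point imposes two conditions on any space of sections of
dimension at least two. Hence there are distinct points
$q_1,\dots,q_r\notin\Sigma$ for which the map
\begin{equation}\label{jets}
H^0(K-\Sigma)\longrightarrow\bigoplus_{i=1}^rH^0(K|_{2q_i})
\end{equation}
is surjective. Let $z_i$ be a uniformizer at $q_i$, and let
$\theta_i\in H^1(T_C)$ be the Schiffer variation at $q_i$, that is, the
coboundary of the polar part $z_i^{-1}\partial/\partial z_i$.

The vectors $(a_i)\in\CC^r$ such that $\sum a_i\theta_i$ lies in the image of
$\KS$ form a space of dimension at least two. Choose independent vectors
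$(a_{i1})$ and $(a_{i2})$ in it. By the definitions of $\KS$ and $\theta_i$,
for $n=1,2$ there is a derivation $\delta_n$ of $\CC$ with an extension
$\partial_n$ to the function field $\CC(C)$ such that:
\begin{itemize}
\item $\partial_n$ preserves $\cO_{C,p}$ for $p\notin\{q_1,\dots,q_r\}$;
\item $\partial_n-a_{in}z_i^{-1}\partial/\partial z_i$ preserves $\cO_{C,q_i}$.
\end{itemize}
We form $\tOm$ using $\delta_1$ and $\delta_2$. Write
$\partial=(\partial_1,\partial_2)$ and $a_i=(a_{i1},a_{i2})\in U$. The vectors
$a_i$ span $U$, so after renumbering we have $a_1\wedge a_2\neq0$.

The derivation $\td-\partial$ of $\CC(C)$ kills the constants. It therefore
lifts each rational one-form $\omega=w\,dz$ to a well-defined rational section
$$\widetilde\omega=w\,(\td z-\partial z)$$
of $\tOm_C$. If $z$ is a uniformizer at a point other than the $q_i$, then
$\partial z$ is regular at that point. At $q_i$, the function
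$\partial z_i-a_i/z_i$ is regular. So if $\omega$ is holomorphic and vanishes
at all the $q_i$, then $\widetilde\omega$ is regular everywhere. Moreover, at a
zero $p$ of such a form,
\begin{equation}\label{values}
p^*\widetilde\omega=-(w\,\partial z)(p)=
\begin{cases}
0&\text{if }p\notin\{q_1,\dots,q_r\},\\
-\dfrac{dw}{dz_i}(q_i)\,a_i&\text{if }p=q_i\text{ and }\omega=w\,dz_i.
\end{cases}
\end{equation}

By \eqref{jets}, for $n=1,2$ there is a form $\omega_n\in H^0(K-\Sigma)$ that
is congruent to $z_n\,dz_n$ modulo $z_n^2$ at $q_n$, and vanishes to order at
least two at every other $q_i$. Put $u_n(p)=p^*\widetilde\omega_n\in U$. By
\eqref{values}, $u_n$ vanishes at every zero of $\omega_n$ except the simple
zero $q_n$, where its value is $-a_n$.

Apply Lemma \ref{residue} to
$\mathrm{pr}_1^*\widetilde\omega_1\wedge\mathrm{pr}_2^*\widetilde\omega_2$.
We obtain a homomorphism
$$I:\CH_0(S)\to\textstyle\bigwedge^2U,\qquad I(p,p')=u_1(p)\wedge u_2(p').$$
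Both $u_1$ and $u_2$ vanish on $\Sigma$, so $I$ kills $p\times K$, $K\times p$
and $(p,p')$ for $p,p'\in\Sigma$. Representing $K$ by $\dv\omega_1$, we also
find
$$I(\Delta_*K)=u_1(q_1)\wedge u_2(q_1)=0.$$
Thus $I$ vanishes on $V(\Sigma)$. On the other hand,
\[
I(K\times K)=I(\dv\omega_1\times\dv\omega_2)=a_1\wedge a_2\neq0.\qedhere
\]
\end{proof}

\section{Curves through the origin of a Jacobian}\label{bundle}

Let $h:Y\to J$ be the normalization of an integral curve through $0$. Put
$d=\deg h^*\Theta$, and let $\fm=h^{-1}(0)$ be the scheme-theoretic fiber. The
degree $m$ of $\fm$ is the multiplicity of $h(Y)$ at $0$.

Let $\cL$ be the pullback to $C\times Y$ of a Poincar\'e bundle on $C\times J$,
normalized at a point of $C$. It has degree zero on the fibers of both
projections, it is trivial on $C\times\fm$, and by
\cite[Chapter VIII, \S2]{ACGH} it satisfies
\begin{equation}\label{poincare}
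\cL^2=-2d.
\end{equation}

On $S\times Y=C\times C\times Y$, consider the line bundle and the divisor
$$\cN=\mathrm{pr}_{13}^*\cL\otimes\mathrm{pr}_{23}^*\cL^{-1},
\qquad R=\Delta\times Y+S\times\fm.$$
The bundle $\cN$ is canonically trivial on $\Delta\times Y$. A trivialization
$\lambda$ of $\cL$ on $C\times\fm$ gives the trivialization
$\mathrm{pr}_{13}^*\lambda/\mathrm{pr}_{23}^*\lambda$ of $\cN$ on $S\times\fm$.
These two agree on $\Delta\times\fm$, so they glue to an isomorphism
$\cN|_R\cong\cO_R$. Using it, we define
$$G=\{(b,a)\in\cO\oplus\cN\ :\ b|_R=a|_R\}.$$
The two projections give exact sequences
\begin{equation}\label{seqs}
0\to\cN(-R)\to G\to\cO\to0,\qquad 0\to\cO(-R)\to G\to\cN\to0.
\end{equation}
So $G$ is a rank two bundle with $c_1(G)=\cN-R$ and $c_2(G)=0$. The involution
$\sigma$ inverts both $\cN$ and its trivialization on $R$. Hence
\begin{equation}\label{symmetry}
\sigma^*G\otimes\cN\cong G.
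\end{equation}

A subscript $y$ will denote restriction to $S\times\{y\}$. For every $y\in Y$,
including the points of $\fm$, the bundle $\cN_y$ is numerically trivial and
$\cO(-R)_y\cong\cO_S(-\Delta)$.

\begin{lem}\label{unstable}
Let $t>\tau$ be a rational number with $(t+1)d<(t+g)m$. Then no $G_y$ is
$T_t$-semistable.
\end{lem}

\begin{proof}
Suppose that $G_y$ is $T_t$-semistable. By Theorem \ref{mr}, there are $N>0$
and a smooth curve $T\equiv NT_t$ in $S$ such that $G$ is semistable on
$T\times\{y\}$.

We compute on the surface $T\times Y$. There $R$ is a sum of fibers of the two
projections, so $\cN\cdot R=0$, and $R^2=2m(\Delta\cdot T)=4N(t+g)m$. The bundle
$\cN$ is trivial on $\Delta\times Y$. By \eqref{poincare}, it has square $-2d$
on both $C\times\{x\}\times Y$ and $\{x\}\times C\times Y$. Since
$T\equiv N((t+1)F-\Delta)$, its square on $T\times Y$ is $-4N(t+1)d$. Therefore
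$$c_1(G)^2-4c_2(G)=4N\bigl((t+g)m-(t+1)d\bigr)>0$$
on $T\times Y$.

Let $A\to G|_{T\times Y}$ be given by Theorem \ref{bog}. By the Hodge index
theorem, $2A-c_1(G)$ has positive degree on the nonzero nef class
$T\times\{y\}$. The map $A\to G$ does not vanish identically on that curve.
This contradicts semistability.
\end{proof}

\begin{lem}\label{destab}
Assume that \eqref{pic} holds and that $d<em$. Then there is a line bundle $M$
on $S\times Y$ and a section $(b,a)$ of $G\otimes M$ with the following
properties.
\begin{itemize}
\item[(a)] The zero scheme $Z$ of the section is $\sigma$-invariant and has
codimension at least two, and $\sigma^*M\cong M\otimes\cN$.
\item[(b)] For every $y\in Y$, the sections $b_y\in H^0(M_y)$ and
$a_y\in H^0(M_y\otimes\cN_y)$ are both nonzero.
\item[(c)] We have $M_y\equiv jF-kP$, for integers $j\geq1$ and $k\geq0$ with
$$(2j-1)\tau<(2k+1)g.$$
\end{itemize}
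\end{lem}

\begin{proof}
The inequality $d<em$ says that $(\tau+1)d<(\tau+g)m$. So there is a rational
$t>\tau$ to which Lemma \ref{unstable} applies. Semistability is an open
condition \cite[\S2.3]{HL}, so $G$ is not $T_t$-semistable on the generic fiber
of $S\times Y\to Y$. Extend the maximal destabilizing subsheaf on that fiber to
a saturated subsheaf of $G$. This subsheaf is reflexive of rank one on a smooth
variety, so it is a line bundle, which we call $M^{-1}$. Its inclusion in $G$
is the section $(b,a)$. Since $c_1(G_y)\equiv-\Delta$, we have
\begin{equation}\label{slope}
M_y\cdot T_t<\tfrac12\,\Delta\cdot T_t=t+g.
\end{equation}

(a) Saturation gives the bound on the codimension. The class $T_t$ is
$\sigma$-invariant, $\cN$ is numerically trivial on the generic fiber, and the
maximal destabilizing subsheaf is unique. So the isomorphism \eqref{symmetry}
carries $\sigma^*M^{-1}\otimes\cN$ onto $M^{-1}$. This gives the other two
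assertions.

(b) By (a), the section restricts to a nonzero section of $G_y\otimes M_y$. If
$b_y$ or $a_y$ were zero, then by \eqref{seqs} the class $M_y-\Delta$ would be
numerically equivalent to an effective divisor. This would give
$M_y\cdot T_t\geq2(t+g)$, contrary to \eqref{slope}.

(c) The numerical class of $M_y$ is $\sigma$-invariant by (a). By \eqref{pic},
it equals $jF-kP$ for some integers $j$ and $k$. By (b), we have
$2j=M_y\cdot F\geq0$. If $j=0$, then $a_y$ and $b_y$ vanish nowhere, since $F$
is ample. Then $\cN_y$ is trivial, which is false when $h(y)\neq0$. So
$j\geq1$.

By \eqref{numbers}, inequality \eqref{slope} reads $2jt-2gk<t+g$, or
$(2j-1)t<(2k+1)g$. This implies both $k\geq0$ and the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{upper}, it suffices to prove that $d\geq em$ for every curve $Y$
as above. Suppose that $d<em$. Since $c(C)<g-1$, the decomposition \eqref{pic}
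holds, and we may take $M$, $(b,a)$, $Z$, $j$ and $k$ as in Lemma \ref{destab}.

\medskip\noindent\emph{Case 1: $k=0$.}
Here part (c) of the lemma gives
$$j<\frac{g+\tau}{2\tau}\leq e.$$
Choose a general point $x\in C$, and let $A_0$ and $B_0$ be the divisors of $a$
and $b$ on $C\times\{x\}\times Y=C\times Y$. They have degree $j$ on the fibers
$C\times\{y\}$, and $A_0-B_0\equiv\cL$. By part (b) and the generality of $x$,
neither contains a fiber over a point of $\fm$. By the definition of $G$, the
sections $a$ and $b$ agree on $C\times\fm$.

Remove from $A_0$ and $B_0$ their common part. Its local equation is a
nonzerodivisor on $C\times\fm$, so the residual sections still agree there.
Next remove any remaining components of the form $C\times\{y\}$. These are
disjoint from $C\times\fm$. Removing them does not change the square of the
difference, because $\cL$ has degree zero on them.

We are left with divisors $A$ and $B$ that have no common component, are finite
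of the same degree $n\leq j$ over $Y$, and cut out the same subscheme of
$C\times\fm$. They satisfy $(A-B)^2=-2d\neq0$, so $n\geq1$. Proposition
\ref{smallprop} now gives $d\geq em$, a contradiction.

\medskip\noindent\emph{Case 2: $k\geq1$.}
Fix a point $y_0$ of $\fm$. The bundle $\cN_{y_0}$ is trivial, so $M_{y_0}$ is
$\sigma$-invariant by part (a). By \eqref{pic}, it follows that
$$M_{y_0}\cong(L\boxtimes L)(-k\Delta)$$
for some line bundle $L$ on $C$, of degree $j+k$.

The scheme $Z$ is empty or of pure codimension two, and its cycle represents
$c_2(G\otimes M)$. Intersect this cycle with $S\times\{y_0\}$. The components of
$Z$ that lie in fibers over $Y$ contribute zero to $\CH_0(S)$. The other
components contribute a $\sigma$-invariant effective zero-cycle $\zeta$,
possibly zero. By \eqref{seqs},
\begin{equation}\label{c2}
\zeta\sim M_{y_0}\cdot(M_{y_0}-\Delta)\qquad\text{in }\CH_0(S).
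\end{equation}

We first take degrees. By \eqref{numbers}, the degree $\ell$ of $\zeta$ equals
$2j(j-1)-2gk(k+1)$, so
$$2\ell=(2j-1)^2-g(2k+1)^2+g-1.$$
Part (c) and the bound $\tau\geq\sqrt g$ give $0<2j-1<(2k+1)\sqrt g$. Hence
$2\ell\leq g-2$.

Let $\zeta_1=\mathrm{pr}_{1*}\zeta$, and let $\Sigma\subset C$ be its support.
Since $\zeta$ is $\sigma$-invariant, it is supported on $\Sigma\times\Sigma$.
The hypothesis on $c(C)$ says that the integer $g-2c(C)-4$ is at least
$(g-3)/2$. Therefore
\begin{equation}\label{size}
|\Sigma|\leq\ell\leq\Bigl\lfloor\frac{g-2}2\Bigr\rfloor\leq g-2c(C)-4.
\end{equation}

Now we expand \eqref{c2} in the Chow group. Put $\kappa=k(k+1)>0$. Using
$\Delta^2=-\Delta_*K$, we have
\begin{align*}
M_{y_0}^2&\sim2\,L\times L-4k\,\Delta_*L-k^2\Delta_*K,\\
M_{y_0}\cdot\Delta&\sim2\,\Delta_*L+k\,\Delta_*K,
\end{align*}
and hence
\begin{equation}\label{relation}
\zeta\sim2\,L\times L-(4k+2)\,\Delta_*L-\kappa\,\Delta_*K.
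\end{equation}
Pushing forward to the first factor gives
$$\nu L\sim\zeta_1+\kappa K,\qquad\text{where }\nu=2\deg L-4k-2.$$
Multiply \eqref{relation} by $\nu^2$ and substitute for $\nu L$. The result is
$$\nu^2\zeta\sim2(\zeta_1+\kappa K)\times(\zeta_1+\kappa K)
-(4k+2)\nu\,\Delta_*(\zeta_1+\kappa K)-\nu^2\kappa\,\Delta_*K.$$
When this is expanded, every term other than $2\kappa^2\,K\times K$ lies in
$V(\Sigma)$. So $2\kappa^2\,K\times K\in V(\Sigma)$. In view of \eqref{size},
this contradicts Proposition \ref{chow}.
\end{proof}

\section{Additional results}\label{additional}

We begin with very general curves.

\begin{proof}[Proof of Corollary \ref{sqrtg}]
Let $\eps_g$ be the Seshadri constant of $\cO(1)$ at $g$ very general points of
the projective plane. For a very general curve $C$ of genus $g$, Ciliberto and
Kouvidakis \cite{CK} proved that $\tau(C)\leq1/\eps_g$; see also
\cite[Corollary 1.7]{Ro}.

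The equality $\eps_g=1/\sqrt g$ is classical for $g=9$. For $g\geq10$ it
follows from the theorem of \cite{OAI}, which states that a plane curve of
degree $n$ with multiplicities $m_i$ at $g\geq10$ very general points satisfies
$\sum m_i<n\sqrt g$. Thus $\tau(C)=\sqrt g$, and Theorem \ref{main} gives
$\eps(J)=(g+\sqrt g)/(1+\sqrt g)=\sqrt g$.
\end{proof}

\begin{rem}
Older estimates already suffice to answer Lazarsfeld's question on the rate of
growth. For very general $C$ of genus $g\geq10$, one has
$\tau(C)\leq\sqrt{g+1}$ by \cite[\S1]{Ro}. Theorem \ref{main} then gives
$$\eps(J)\geq\sqrt{g+1}-\frac1{\sqrt{g+1}+1}>\sqrt{g-1},$$
with no appeal to \cite{OAI}.
\end{rem}

For the other curves covered by Theorem \ref{main}, there are two possibilities.

\begin{cor}
Let $g\geq5$ and $c(C)\leq(g-5)/4$. Then $\eps(J)=\sqrt g$ if and only if
$\tau(C)=\sqrt g$. Otherwise $\eps(J)$ is rational, and the infimum defining it
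is attained by a curve on $C-C$.
\end{cor}

\begin{proof}
The first assertion holds because $(g+\tau)/(1+\tau)$ is strictly decreasing in
$\tau$. Suppose that $\tau>\sqrt g$. Then $T_\tau$ is nef and not ample, and it
has positive square. By the Nakai criterion for real divisors \cite{CP}, there
is an integral curve $\Gamma\subset S$ with $T_\tau\cdot\Gamma=0$. We have
$\Delta\cdot\Gamma=(\tau+1)F\cdot\Gamma>0$, so $\Gamma\neq\Delta$. Since
$s^*\Theta-e\Delta\equiv(e-1)T_\tau$, the ratio of the degree of $s(\Gamma)$ to
its multiplicity at $0$ equals $e$.
\end{proof}

\begin{rem}
For very general curves of genus $5\leq g\leq8$, Theorem \ref{main} reduces the
computation of $\eps(J)$ to that of $\tau(C)$, which we do not carry out here.
In genus $5$, for example, Ross's bound $\tau(C)\leq16/7$ \cite{Ro} gives
$51/23\leq\eps(J)\leq\sqrt5$. For very general curves of genus $2$, $3$ and $4$
one has $\tau=2$, $9/5$ and $2$ (see \cite[\S2]{Ro}), so the formula of
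Theorem \ref{main} also agrees with the known values in those genera.
\end{rem}

The hypothesis on $c(C)$ was used only for \eqref{pic} and for Proposition
\ref{chow}. We do not know whether it can be dropped.

\begin{ques}
Is $\eps(J(C))=(g+\tau(C))/(1+\tau(C))$ for every smooth projective curve $C$
of genus $g\geq2$?
\end{ques}

\end{document}
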